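\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]{\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
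\DeclareMathOperator{\FP}{FPdim}

\title{Hermitian Structures on Braided Fusion Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\cB$ be a braided fusion category over $\mathbb{C}$. We show that $\cB$ can be defined over a CM number field, and that it is Hermitian over such a field whenever it is pivotal. This proves a conjecture of Godfard for all modular and all ribbon fusion categories.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A ribbon category is Hermitian, in the sense of Turaev \cite[II.5]{T}, if its morphisms have antilinear adjoints compatible with the tensor product, the braiding, the twist, and the duals. For a modular category, this structure makes the state spaces of the associated topological field theory into Hermitian spaces, compatibly with gluing. The forms need not be definite. For instance, the Yang--Lee category is Hermitian but not unitary, and its product with the Fibonacci category has no unitary Galois conjugate.

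Godfard has conjectured that no assumption is needed: every modular, ribbon, or braided fusion category over $\mathbb{C}$ should be defined over a CM number field, and be Hermitian over that field \cite[Section 1.3]{Go2}. The braiding cannot be dropped, as Yang \cite{Y} has found a fusion category with no Hermitian structure.

There are two reasons to be interested in this conjecture. The first is topological. Signatures and Toledo invariants of quantum representations form a cohomological field theory \cite{DE}, provided that the invariant forms are compatible with gluing. The second is arithmetic. Ocneanu rigidity places every fusion category over some number field \cite{ENO}, which cannot always be taken to be cyclotomic \cite{MS}. Modular categories are conjectured to be cyclotomic \cite{DHW}. The CM statement is the part of this prediction that concerns complex conjugation.

We prove Godfard's conjecture for modular and ribbon fusion categories, and more generally for pivotal braided fusion categories. We prove its arithmetic half for all braided fusion categories.

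\subsection*{Hermitian Representations}
\addcontentsline{toc}{subsection}{Hermitian Representations}

The closest earlier results are those of \cite{Go1} and \cite{Go2}. There, a braided fusion category $\cB$ is viewed as a system of flat bundles on moduli stacks of curves. Non-abelian Hodge theory deforms all these bundles simultaneously, and Ocneanu rigidity shows that the deformation is trivial. In this way, Godfard proves that every braid group representation attached to $\cB$ is semisimple, carries a variation of Hodge structure, preserves a Hermitian form, and is defined over a CM field.

These forms and fields are obtained one representation at a time. A Hermitian structure on $\cB$ asks for more: all the forms have to be induced by forms on the spaces $\Hom(c,a\otimes b)$. There are two difficulties. The representations are often reducible, so the forms on them involve choices, which have to be made coherently. Moreover, a coherent system of invariant sesquilinear forms need not be Hermitian. We will see that the second difficulty is measured by the double dual functor.

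\subsection*{Hermitian Categories}
\addcontentsline{toc}{subsection}{Hermitian Categories}

We handle the first difficulty with an argument that resembles the method used by D\'ecoppet \cite{D} to classify finite semisimple module 2-categories, which categorifies that of Ostrik \cite{O}. In \cite{D}, one enriches a module over the category acting on it, and shows that the endomorphism algebra of a generator is rigid, meaning that the adjoint of its multiplication is a bimodule map. One then recovers the module from the free modules over this algebra.

Our argument takes place one categorical level lower, with Hilbert space adjoints. When $\cB$ is non-degenerate, we construct a braided category $\cT$ acting on $\cB$ whose morphisms are built from braids. On $\cT$, adjoints with respect to harmonic metrics involve no choices. We prove that $\underline{\End}(\one)$ exists in $\cT$, and that the adjoint of its multiplication is a bimodule map. The adjoints then extend from $\cT$ to $\cB$.

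To state the outcome, let $\cB_t$, $|t|=1$, be the family obtained by rotating the Higgs fields, and let $\cB^{\dagger}$ be the complex conjugate of the opposite category.

\begin{namedthm*}{Theorem \ref{thm:inner}}
For any braided fusion category $\cB$, there are inner products on the spaces $\Hom(c,a\otimes b)$ that identify $\cB_{-1}$ with $\cB^{\dagger}$.
\end{namedthm*}

\noindent By Ocneanu rigidity, each half of the unit circle therefore yields an equivalence $\cB\to\cB^{\dagger}$, that is, a coherent system of sesquilinear forms. The two systems are adjoint to one another. Our second result decides when they agree.

\begin{namedthm*}{Theorem \ref{thm:pivotal}}
The two equivalences $\cB\to\cB^{\dagger}$ are isomorphic if and only if $\cB$ admits a pivotal structure.
\end{namedthm*}

\noindent We apply these results to all the Galois conjugates of $\cB$, and conclude using a theorem of Moret-Bailly on totally real points.

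\begin{namedthm*}{Theorem \ref{thm:main}}
Every braided fusion category over $\mathbb{C}$ is defined over a CM number field. If it is pivotal, then it is Hermitian over a CM number field.
\end{namedthm*}

\noindent It follows that complex conjugation acts by inversion on the Witt group of non-degenerate braided fusion categories. It also follows that the complex conjugate of any fusion category, or fusion 2-category, is Morita equivalent to its monoidal opposite.

We do not prove that a non-pivotal braided fusion category is Hermitian. We know of no such category. The non-pivotal fusion category of Lin and Zheng \cite{LZ} has a pivotal center, and the braided case is discussed as an open problem in \cite{LR}.

\subsection*{Outline}
\addcontentsline{toc}{subsection}{Outline}

Section \ref{sec:prelim} fixes our conventions and states the results that we use on Ocneanu rigidity and harmonic metrics. In section \ref{sec:braids}, we study the category spanned by the braids of $\cB$, and find determinant objects in it. In section \ref{sec:enrichment}, we construct $\cT$ and the algebra $\underline{\End}(\one)$, and prove theorem \ref{thm:inner}. Section \ref{sec:comparing} contains the proofs of the other two theorems and their corollaries.

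\section{Braided Fusion Categories and Flat Bundles}\label{sec:prelim}

\subsection{Gauge Transformations}

We work over $\mathbb{C}$, and follow the terminology of \cite{EGNO}. Let $\cB$ be a braided fusion category with associator $\alpha$ and braiding $\sigma$. Let $I$ be a set of representatives of its simple objects, and put $V_{ab}^c=\Hom(c,a\otimes b)$. We write $x^{\vee}$ for the dual of an object, and reserve the star for adjoints.

After choosing bases of the spaces $V_{ab}^c$, the associator and the braiding become a tuple $\xi=(F,R)$ of invertible matrices. The group $\Gamma=\prod \mathrm{GL}(V_{ab}^c)$ acts on such tuples by change of basis. We say that $\cB$ is \emph{defined over} $K\subseteq\mathbb{C}$ if the orbit of $\xi$ contains a tuple with entries in $K$.

Suppose that the simple objects of $\cB'$ are also labelled by $I$. A \emph{gauge transformation} $g:\cB\to\cB'$ is a family of isomorphisms $V_{ab}^c\to V'^{\,c}_{ab}$ intertwining the associators and the braidings. Equivalently, it is a braided equivalence that preserves the labels. For $u\in(\mathbb{C}^{\times})^I$, the \emph{coboundary} $\partial u$ is the gauge automorphism acting on $V_{ab}^c$ by $u_au_b/u_c$. We write $g\sim g'$ if $g$ and $g'$ differ by a coboundary. This happens exactly when the two monoidal functors are isomorphic.

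We will use three operations on braided fusion categories:
\begin{itemize}
\item the complex conjugate $\overline{\cB}$;
\item the category $\cB^{op}$, in which the arrows are reversed and $\alpha$, $\sigma$ are inverted;
\item the mirror image $\cB^{m}$, with product $(x,y)\mapsto y\otimes x$ and braiding $\sigma_{x,y}^{-1}$.
\end{itemize}
We put $\cB^{\dagger}=\overline{\cB^{op}}$. In the dual bases, its matrices are $\xi^{\dagger}=((F^*)^{-1},(R^*)^{-1})$. A gauge transformation $g:\cB\to\cB'$ induces $g^{\dagger}=(g^*)^{-1}:\cB^{\dagger}\to\cB'^{\dagger}$.

We use Ocneanu rigidity in the following form (see \cite[Theorems 2.28 and 2.31]{ENO} and \cite{Go2}).
\begin{enumerate}
\item[(O1)] The category $\cB$ is defined over a number field.
\item[(O2)] A continuous path of tuples that define braided fusion categories stays in one $\Gamma$-orbit. It therefore lifts to a continuous path in $\Gamma$.
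\item[(O3)] The category $\cB$ has finitely many braided autoequivalences up to isomorphism.
\end{enumerate}

\begin{Lemma}\label{lem:coboundary}
A gauge automorphism $g$ of $\cB$ is a coboundary in each of the following cases:
\begin{enumerate}
\item It is joined to the identity by a path of gauge automorphisms.
\item Its matrices are diagonalizable with positive eigenvalues.
\end{enumerate}
\end{Lemma}
\begin{proof}
The coboundaries form a closed subgroup of the group of gauge automorphisms, and it has finite index by (O3). This proves the first case. In the second case, we have $g^N=\partial u$ for some $N\geq 1$. Positivity gives $g^N=\partial|u|$, and then $g=\partial(|u|^{1/N})$.
\end{proof}

\subsection{Hermitian Structures}

Let $K\subseteq\mathbb{C}$ be a subfield that is stable under complex conjugation.

\begin{Definition}\label{def:hermitian}
The category $\cB$ is \emph{Hermitian over} $K$ if there are bases in which $\xi$ has entries in $K$, and an element $Q\in\Gamma(K)$ with $Q^*=Q$ and $Q\cdot\xi=\xi^{\dagger}$.
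\end{Definition}

The last equation says that $\alpha$ and $\sigma$ preserve the Hermitian forms induced by $Q$. We check that this gives Turaev's notion.

\begin{Lemma}\label{lem:turaev}
Let $\cB$ be a ribbon fusion category that is Hermitian over $K$, and assume that $K$ contains the eigenvalues of the twist $\theta$. Then $\cB$ is the complexification of a Hermitian ribbon category over $K$ in the sense of \cite[II.5]{T}.
\end{Lemma}
\begin{proof}
Take as objects the sums $\bigoplus_a M_a\otimes a$, where the $M_a$ are non-degenerate Hermitian spaces over $K$. The multiplicity space of $c$ in a tensor product is the orthogonal sum of the spaces $M_a\otimes N_b\otimes V_{ab}^c$. Taking adjoints is an antilinear contravariant involution $f\mapsto\overline{f}$, which commutes with $\otimes$ and makes $\alpha$ and $\sigma$ unitary.

After multiplying $Q$ by a coboundary with values in $K\cap\mathbb{R}$, the isomorphism $\one\otimes\one\to\one$ is unitary. The unit constraints are then unitary too. So is the twist, whose eigenvalues are roots of unity.

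It remains to choose the duals. By taking orthogonal sums, it is enough to treat a simple object $x$. Let $b:\one\to x\otimes x^{\vee}$ and $d:x^{\vee}\otimes x\to\one$ be a duality, and put
$$d'=d\,\sigma_{x,x^{\vee}}(\theta_x\otimes 1),\qquad b'=(1\otimes\theta_x^{-1})\,\sigma^{-1}_{x^{\vee},x}\,b.$$
Turaev's remaining axioms are $\overline{b}=d'$ and $\overline{d}=b'$. Both $(b',d')$ and $(\overline{d},\overline{b})$ are dualities, so $\overline{b}=\lambda d'$ and $\overline{d}=\lambda^{-1}b'$ for some $\lambda\in K^{\times}$. The scalar $\overline{b}\,b=\lambda\dim(x)$ is real, and $\dim(x)$ is real and non-zero \cite[Theorem 2.3]{ENO}. Hence $\lambda$ is real. Dividing the form on $x^{\vee}$ by $\lambda$ gives the two axioms.
\end{proof}

\subsection{The Circle Action}\label{sub:circle}

A \emph{word} is a bracketed sequence of elements of $I$, possibly empty. We use the same letter for a word and for its value in $\cB$. The \emph{degree} of a word is the element of $\mathbb{N}^I$ that counts its letters.

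We recall the geometric description of $\cB$ given in \cite[Section 2]{Go2}. Fix a sufficiently divisible integer $r$, and let $M_n={}^1\overline{\mathcal{M}}_{0,n}(r)$. This is a connected smooth proper Deligne--Mumford stack, built from configurations of $n$ points in the plane up to translation and scaling. The stacks $M_1$ and $M_2$ have dimension zero.

The category $\cB$ determines flat bundles $\cV(c;a_1,\dots,a_n)$ on $M_n$. They come with compatible flat isomorphisms for gluing, for permuting the points, and for forgetting a point labelled $\one$. Conversely, such a system of bundles, with the fusion rules of $\cB$, determines a braided fusion category. A word $W$ in the letters $a_1,\dots,a_n$ gives a boundary point $p_W$, at which the fiber is $\Hom(c,W)$. Associators and braidings are parallel transports along standard paths, and these paths generate the fundamental groupoid on the points $p_W$. By \cite[Theorem 1.1]{Go2}, all these flat bundles are semisimple.

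We also recall the theory of harmonic metrics from \cite{C} and \cite{S1}, extended to smooth proper Deligne--Mumford stacks in \cite{S2}. A metric on a flat bundle splits the connection as $D=D^u+\phi+\phi^*$, where $D^u$ is a metric connection and $\phi$ has type $(1,0)$. Every semisimple flat bundle admits a (pluri)harmonic metric, and the following hold.
\begin{enumerate}
\item[(H1)] Flat morphisms between harmonic bundles commute with $D^u$, $\phi$, and $\phi^*$. In particular, their adjoints are flat, and two harmonic metrics on the same bundle differ by a flat automorphism.
\item[(H2)] Sums, tensor products, duals, conjugates, and holomorphic or antiholomorphic pullbacks of harmonic metrics are harmonic.
\item[(H3)] For $|t|=1$, the connection $D_t=D^u+t\phi+\overline{t}\phi^*$ is flat, and the metric is harmonic for it.
\end{enumerate}
By (H1), the connection $D_t$ does not depend on the harmonic metric. Note also that the inner product of a $D$-flat section with a $D_{-1}$-flat section is constant. Applying the circle action of (H3) to a whole system of bundles is the method of \cite{Go1}.

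\begin{Proposition}\label{prop:circle}
For $|t|=1$, there is a braided fusion category $\cB_t$ that differs from $\cB$ only in its associator $\alpha_t$, and has the following properties:
\begin{enumerate}
\item On words, $\alpha_t$ is parallel transport for $D_t$. It is continuous in $t$, and we have $\cB_1=\cB$ and $(\cB_t)_{t'}=\cB_{tt'}$.
\item We have $\alpha_t=\alpha$ whenever one of the three arguments is a multiple of $\one$.
\item A gauge transformation $\cB\to\cB'$ is also a gauge transformation $\cB_t\to\cB'_t$. The construction is compatible with passing to fusion subcategories.
\item We have $(\cB^{op})_t=(\cB_t)^{op}$, $(\overline{\cB})_t=\overline{\cB_t}$, and $(\cB^m)_t=(\cB_{\overline{t}})^m$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By (H1) and (H2), the gluing, permutation, and forgetful isomorphisms remain flat when each $D$ is replaced by $D_t$. We let $\cB_t$ be the resulting category. Nothing changes over $M_2$, so the tensor product and the braiding are those of $\cB$. The first property follows from (H3).

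The second property holds because the relevant bundles are pulled back from $M_2$. The third follows from (H1), as a gauge transformation induces flat isomorphisms of bundles.

The bundles of $\cB^{op}$ and $\overline{\cB}$ are the duals and the conjugates of those of $\cB$, and both operations commute with $D\mapsto D_t$. Finally, the reflection $z\mapsto-\overline{z}$ of the plane reverses words and inverts crossings. The bundles of $\cB^m$ are therefore the pullbacks of those of $\cB$ along this reflection. As it is antiholomorphic, it exchanges $\phi$ and $\phi^*$.
\end{proof}

\section{The Category Spanned by Braids}\label{sec:braids}

\subsection{Definition}

Consider the category whose objects are words, and whose morphisms $W\to W'$ are the linear combinations in $\cB$ of the letter-preserving braids from $W$ to $W'$. There are no non-zero morphisms between words of different degrees.

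\begin{Definition}
We write $\cP$ for the completion of this category under direct sums and summands. It is an $\mathbb{N}^I$-graded braided category, with a faithful braided functor $U:\cP\to\cB$. An object $x$ of $\cP$ is \emph{trivial} if $Ux$ is a multiple of $\one$.
\end{Definition}

\begin{Definition}
A \emph{metric} on a braided category is a structure of $C^*$-category such that $(f\otimes g)^*=f^*\otimes g^*$, and such that the braiding and the unit constraints are unitary. We do not require the associator to be unitary.
\end{Definition}

\begin{Proposition}\label{prop:metricP}
The category $\cP$ is semisimple, and it has a metric such that $\alpha^*=\alpha_{-1}^{-1}$. In particular, $\alpha_{x,y,z}$ is unitary if one of $x$, $y$, $z$ is trivial.
\end{Proposition}
\begin{proof}
Fix a non-zero degree $\mathbf{n}$ of total size $n$. Let $X_{\mathbf{n}}$ be the stack quotient of $M_n$ by the permutations preserving the letters. Let $\cV_{\mathbf{n}}=\bigoplus_c\cV_{\mathbf{n}}(c)$ be the flat bundle on $X_{\mathbf{n}}$ whose fiber at $p_W$ is $\bigoplus_c\Hom(c,W)$. It is semisimple, because it becomes so on a finite cover.

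The space $\cP(W,W')$ is the span of the parallel transports from $p_W$ to $p_{W'}$. By the double centralizer theorem, it consists of all the linear maps between the two fibers that commute with the flat endomorphisms of $\cV_{\mathbf{n}}$. By (H1), these spaces are stable under adjoints for a harmonic metric, and the adjoints do not depend on the harmonic metric. Thus the words form a $C^*$-category with finite-dimensional morphism spaces. We take the objects of $\cP$ to be orthogonal sums of self-adjoint idempotents of words, so that $\cP$ is a semisimple $C^*$-category.

The pullback of $\cV_{\mathbf{n}+\mathbf{m}}$ along the gluing map $X_{\mathbf{n}}\times X_{\mathbf{m}}\to X_{\mathbf{n}+\mathbf{m}}$ is
$$\bigoplus_{a,b,c}V_{ab}^c\otimes\cV_{\mathbf{n}}(a)\boxtimes\cV_{\mathbf{m}}(b).$$
A morphism $f\otimes g$ is a combination of parallel transports in this bundle. Its adjoint is therefore the same for all the harmonic metrics on the bundle. The metric pulled back from $\cV_{\mathbf{n}+\mathbf{m}}$ gives $(f\otimes g)^*$, and an orthogonal sum of product metrics gives $f^*\otimes g^*$. Both are harmonic by (H2), so these two morphisms are equal.

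The braiding of two words is transport along a path coming from $M_2$, on which $\phi$ vanishes, so it is unitary. The empty word is a strict unit. Finally, $\alpha^*\alpha_{-1}=1$ because the pairing between $D$-flat and $D_{-1}$-flat sections is constant. The last assertion follows from the second part of proposition \ref{prop:circle}.
\end{proof}

\subsection{Determinant Objects}

The category $\cP$ has no duals. We will create them by inverting analogues of the determinant representation, as is done in type $A$ in \cite{KW}. To find such objects, we compare two growth rates. For an object $Y$ of a braided fusion category, let $\Sym^nY$ be the largest subobject of $Y^{\otimes n}$ on which the braid group acts trivially.

\begin{Lemma}\label{lem:sym}
We have $\FP(\Sym^nY)\leq e^{o(n)}$.
\end{Lemma}
\begin{proof}
Let $d$ be the largest Frobenius--Perron dimension of a simple object. Let $Z=Z_1\oplus\dots\oplus Z_w$ be a sum of simple objects. Braids permute the summands $Z_{j_1}\otimes\dots\otimes Z_{j_k}$ of $Z^{\otimes k}$. Hence $\Sym^kZ$ projects injectively to the sum of those with $j_1\leq\dots\leq j_k$, and
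$$\FP(\Sym^kZ)\leq(k+1)^wd^k.$$
Now take $Z=\Sym^mY$. For $0\leq j<m$, we have $\Sym^{km+j}Y\subseteq\Sym^kZ\otimes Y^{\otimes j}$. It follows that $\limsup_n\FP(\Sym^nY)^{1/n}\leq d^{1/m}$, and $m$ is arbitrary.
\end{proof}

From now until the proof of theorem \ref{thm:inner}, we assume that $\cB$ is non-degenerate. We omit associators in the rest of this subsection.

Let $z$ be a simple object. We define a subobject $J_z(W)\subseteq W\otimes z$ by induction on the length of $W$. We set $J_z(\emptyset)=z$. To define $J_z(Wa)$, we take the kernel of $1_W\otimes(\sigma_{a,z}\sigma_{z,a}-1)$ on $J_z(W)\otimes a$, and apply $1_W\otimes\sigma_{z,a}$ to it.

If $W$ has length $m$, then $J_z(W)$ is the common fixed subobject of the standard pure braids $\gamma_1,\dots,\gamma_m$, where $\gamma_j$ makes $z$ encircle the $j$-th strand. Each $\gamma_j$ is obtained from the double braiding of $z$ with the last strand, by conjugating with a braid of $W$ that moves the $j$-th strand to the end.

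\begin{Lemma}\label{lem:decay}
Let $z\not\cong\one$, and put $\epsilon=\FP(\cB)^{-2}$. If every letter occurs at least $n$ times in $W$, then
$$\FP(J_z(W))\leq(1-\epsilon)^n\FP(W)\FP(z).$$
\end{Lemma}
\begin{proof}
Appending a letter $a$ multiplies $\FP(J_z(W))$ by at most $\FP(a)$. By non-degeneracy, there is a letter $a$ with $\sigma_{a,z}\sigma_{z,a}\neq1$. It is enough to gain a factor $1-\epsilon$ for this letter.

Put $J=J_z(W)$, and let $C$ be the image of $J\otimes a$ under $e=1_W\otimes(\sigma_{a,z}\sigma_{z,a}-1)$. Let $y$ be simple and let $f:y\to J$ be non-zero. The mate $W^{\vee}\otimes y\to z$ of $f$ is an epimorphism, so $e(f\otimes1_a)\neq0$. Thus $\Hom(y,J)$ embeds in $\Hom(y\otimes a,C)$, and
$$\dim\Hom(y,J)\leq\FP(y)\FP(a)\FP(C).$$
Multiplying by $\FP(y)$ and summing over $y$ gives
$$\FP(J)\leq\FP(\cB)\FP(a)\FP(C).$$
As $\FP(a)^2\leq\FP(\cB)$, we get $\FP(C)\geq\epsilon\FP(J)\FP(a)$. The claim follows, since $\FP(J_z(Wa))=\FP(J)\FP(a)-\FP(C)$.
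\end{proof}

\begin{Proposition}\label{prop:determinant}
For every $\mathbf{m}\in\mathbb{Z}_{>0}^I$, there is an object $\Delta$ of $\cP$, whose degree is a positive multiple of $\mathbf{m}$, such that $U\Delta\cong\one$.
\end{Proposition}
\begin{proof}
It suffices to find a non-zero trivial object $\delta$ in such a degree. Indeed, suppose that $U\delta\cong\one^{\oplus k}$. As $U$ is faithful, the braid group acts on $\delta^{\otimes k}$ through the symmetric group, and we let $\Delta$ be the image of the antisymmetrizer.

Suppose that there is no such $\delta$. Let $W_n$ be a word of degree $n\mathbf{m}$. For a simple object $\lambda$ of $\cP$ of this degree, put $S_{\lambda}=\cP(\lambda,W_n)$ and $k_{\lambda}=\dim\Hom(\one,U\lambda)$. The $S_\lambda$ are distinct irreducible representations of the group of letter-preserving braids, and
$$H_n:=\Hom(\one,W_n)\cong\bigoplus_{\lambda}S_{\lambda}^{\oplus k_{\lambda}}.$$

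We first bound the multiplicities. We may order $W_n$ so that equal letters are adjacent. An endomorphism of $H_n$ that commutes with the braids of each block is an element of
$$\Hom_{\cB\boxtimes\cB^{op}}\Big(\one,\ \bigotimes_a\Sym^{nm_a}(a\boxtimes a)\Big).$$
By lemma \ref{lem:sym}, we get $\sum_{\lambda}k_{\lambda}^2\leq e^{o(n)}$.

Next, we bound the sum of the $\dim S_{\lambda}$ with $k_{\lambda}\neq0$. For a word $W=W'a$, let $\ell=\sigma_{a,W'}\sigma_{W',a}$. Every morphism $\one\to W'\otimes a$ factors through $a^{\vee}\otimes a$. By naturality, $\ell$ therefore acts on $\Hom(\one,W)$ by a scalar $\kappa_a$ that only depends on $a$. We apply this to the word $W'za$, and conjugate by $1_{W'}\otimes\sigma_{a,z}$. The result is
\begin{equation}\label{eqn:sphere}
(\ell\otimes1_z)(1_{W'}\otimes\sigma_{z,a}\sigma_{a,z})=\kappa_a\quad\text{on }\Hom(\one,W\otimes z).
\end{equation}
If $k_{\lambda}\neq0$, then $\ell$ acts by $\kappa_a$ on $\cP(\lambda,W'a)$, for every word $W'a$ of degree $n\mathbf{m}$. By (\ref{eqn:sphere}), the double braiding of $z$ with the last strand then acts trivially on $\cP(\lambda,W'a)\otimes\Hom(\one,U\lambda\otimes z)$. As this holds for every ordering of the letters, all the $\gamma_j$ act trivially, and
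$$S_{\lambda}\otimes\Hom(\one,U\lambda\otimes z)\subseteq\Hom(\one,J_z(W_n)).$$
Since $\lambda$ is not trivial, the left-hand side is non-zero for some $z\not\cong\one$. Lemma \ref{lem:decay} now gives
\begin{equation}\label{eqn:small}
\dim H_n\leq e^{o(n)}\sum_{z\not\cong\one}\FP(J_z(W_n))\leq e^{o(n)}(1-\epsilon)^n\FP(W_1)^n.
\end{equation}

On the other hand, some simple object $y$ occurs in $W_n$ with multiplicity at least $\FP(W_1)^n/\sum_a\FP(a)$. As $y^{\vee}$ is a summand of a power of $W_1$, whose exponent $j$ can be bounded independently of $y$, the same lower bound holds for $\dim H_{n+j}$. This contradicts (\ref{eqn:small}) for large $n$.
\end{proof}

\section{Enrichment over the Category of Braids}\label{sec:enrichment}

\subsection{Definition}

We replace $\cB$ by the equivalent braided category with the same objects as $\cP$, and with morphisms $\cB(x,y)=\Hom(Ux,Uy)$. Thus $\cP$ is a subcategory of $\cB$ containing all the objects.

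By proposition \ref{prop:determinant}, we can choose objects $\Delta_i$ of $\cP$, for $i\in I$, together with isomorphisms $v_i:\one\to\Delta_i$ in $\cB$. We choose them so that their degrees are linearly independent and have positive entries. For $\mathbf{k}\in\mathbb{N}^I$, we write $v^{\mathbf{k}}:\one\to\Delta^{\mathbf{k}}$ for the corresponding tensor product, taken in a fixed order.

\begin{Definition}
The category $\cT$ has the same objects as $\cP$. The space $\cT(x,y)$ is the subspace of $\cB(x,y)$ spanned by the morphisms
$$[f]=(1_y\otimes v^{\mathbf{l}})^{-1}\,f\,(1_x\otimes v^{\mathbf{k}}),\qquad f\in\cP(x\otimes\Delta^{\mathbf{k}},y\otimes\Delta^{\mathbf{l}}).$$
\end{Definition}

\begin{Proposition}\label{prop:T}
The category $\cT$ is a semisimple rigid braided subcategory of $\cB$. The formula $[f]^*=[f^*]$ defines a metric on $\cT$ extending that of $\cP$.
\end{Proposition}
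\begin{proof}
In $\cP$, there are structural isomorphisms
\begin{equation}\label{eqn:structural}
(x\otimes\Delta^{\mathbf{k}})\otimes(x'\otimes\Delta^{\mathbf{j}})\cong(x\otimes x')\otimes\Delta^{\mathbf{k}+\mathbf{j}}.
\end{equation}
They can be built from braidings and from associators with a trivial argument. They are therefore unitary by proposition \ref{prop:metricP}. By naturality in $\cB$, they carry $(1\otimes v^{\mathbf{k}})\otimes(1\otimes v^{\mathbf{j}})$ to $1\otimes v^{\mathbf{k}+\mathbf{j}}$.

Let $x$ and $y$ be homogeneous. If $f\neq0$, then $\mathbf{l}-\mathbf{k}$ is determined by their degrees. Once $(\mathbf{k},\mathbf{l})$ is fixed, $f$ is determined by $[f]$. Passing to $(\mathbf{k}+\mathbf{j},\mathbf{l}+\mathbf{j})$ replaces $f$ by $f\otimes1_{\Delta^{\mathbf{j}}}$, conjugated by (\ref{eqn:structural}). Hence $\cT(x,y)$ is a directed union of morphism spaces of $\cP$, along maps that commute with adjoints.

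After enlarging the exponents, composites and tensor products in $\cT$ are computed in $\cP$, up to conjugation by (\ref{eqn:structural}). It follows that $\cT$ is a braided subcategory, and that the formula defines a metric on it.

The directed union stabilizes, because $\cB(x,y)$ is finite-dimensional. So every homogeneous object $x$ is isomorphic in $\cT$ to some $x\otimes\Delta^{\mathbf{k}}$, all of whose endomorphisms lie in $\cP$. The idempotents of this object split, and so $\cT$ is semisimple.

For rigidity, we use \cite[Theorem 1.1]{EP}. It concerns Cauchy complete linear braided categories with finite-dimensional morphism spaces and $\End(\one)=\mathbb{C}$. It states that an indecomposable object $x$ is dualizable if $\one$ is a summand of some $y\otimes x$, and if $\dim\End(x^{\otimes n})<n!$ for some $n$.

Each letter $a$ is simple in $\cT$, and $\dim\cT(a^{\otimes n},a^{\otimes n})\leq\FP(a)^{2n}$. Moreover, $\one\cong\Delta_i$ is a summand of a word ending in $a$. So all the letters are dualizable, and they generate $\cT$.
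\end{proof}

\subsection{The Endomorphism Algebra of the Unit}

The inclusion $\cT\subseteq\cB$ makes $\cB$ a module category over $\cT$, generated by $\one$. We have not shown that $\cT$ is finite, so the existence of $\underline{\End}(\one)$ needs an argument. Let $\cE$ be the full subcategory of $\cT$ on the trivial objects.

\begin{Lemma}\label{lem:trivial}
If $y$ is simple in $\cT$ and $\cB(\one,y)\neq0$, then $y$ belongs to $\cE$.
\end{Lemma}
\begin{proof}
Let $v\in\cB(\one,y)$ be non-zero, and let $x$ be any object. The morphism $\sigma_{x,y}\sigma_{y,x}-1$ annihilates $v\otimes1_x$. Its mate $y\to y\otimes x\otimes x^{\vee}$ lies in $\cT$ and annihilates $v$. As $y$ is simple, this mate is either zero or a split monomorphism, so it is zero. Thus $y$ is transparent in $\cB$, and it is trivial by non-degeneracy.
\end{proof}

\begin{Lemma}\label{lem:finite}
The functor $\cB(\one,-)$ identifies $\cE$ with $\mathrm{Rep}(G)$ for a finite group $G$.
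\end{Lemma}
\begin{proof}
The category $\cE$ is rigid and symmetric, and $\cB(\one,-)$ is a fiber functor on it. Let $G$ be the associated affine group scheme. As we are over $\mathbb{C}$, it is enough to show that $G(\mathbb{C})$ is finite.

By lemma \ref{lem:trivial}, the group $G(\mathbb{C})$ acts on $\cB(\one,y)$ for every object $y$. This action commutes with the morphisms of $\cT$ and with tensor products of vectors. Through the isomorphisms $\cB(x,y)\cong\cB(\one,y\otimes x^{\vee})$, it acts on all the morphism spaces of $\cB$, and fixes those of $\cT$. Under these isomorphisms, composition and tensor product are given by tensoring two vectors and applying a morphism of $\cT$. Hence $G(\mathbb{C})$ acts faithfully on $\cB$ by braided automorphisms that fix the objects.

By (O3), the elements $g$ whose action is isomorphic to the identity form a subgroup of finite index. For such an element, there is a monoidal family of isomorphisms $u_x$ with $g(f)=u_yfu_x^{-1}$ for all $f:x\to y$. This family commutes with the morphisms of $\cT$, and it is a scalar on each letter. It therefore acts on homogeneous objects through a character of $\mathbb{Z}^I$.

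As $v_i$ lies in $\cT$, this character is trivial on the degree of each $\Delta_i$. These degrees span a subgroup of finite index, so only finitely many characters can occur. The character determines $g$, which proves the lemma.
\end{proof}

By the last two lemmas, the functor $\cB(-,\one)$ on $\cT$ is represented by the algebra
$$A=\underline{\End}(\one)=\mathrm{Fun}(G)$$
in $\cE$. The universal morphism $\varepsilon\in\cB(A,\one)$ is evaluation at the identity of $G$, and it is a morphism of algebras. We write $m$ for the multiplication of $A$. The next lemma plays the role that the rigidity of $\underline{\End}(M)$ plays in \cite{D}.

\begin{Lemma}\label{lem:rigid}
After replacing $A$ by an isomorphic algebra, the adjoint $m^*$ is a morphism of $(A,A)$-bimodules.
\end{Lemma}
\begin{proof}
By proposition \ref{prop:metricP}, the associator of $\cE$ is unitary, so $\cE$ is a unitary fusion category. Every monoidal equivalence between unitary fusion categories is monoidally isomorphic to a unitary one \cite{R}. We may therefore work in the category of unitary representations of $G$. There, we give $\mathrm{Fun}(G)$ the inner product for which the delta functions are orthonormal. Then $m^*(\delta_g)=\delta_g\otimes\delta_g$, which defines a bimodule map.
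\end{proof}

We now extend the metric using free modules. In the unitary setting, this construction is due to M\"uger \cite{M}.

\begin{Proposition}\label{prop:metricB}
The metric of $\cT$ extends to a metric on $\cB$.
\end{Proposition}
\begin{proof}
By rigidity, composition with $\varepsilon\otimes1_y$ gives an isomorphism $\cT(x,A\otimes y)\cong\cB(x,y)$. So, for $f\in\cB(x,y)$, there is a unique left $A$-module map $\widetilde{f}:A\otimes x\to A\otimes y$ in $\cT$ such that
$$(\varepsilon\otimes1_y)\widetilde{f}=f(\varepsilon\otimes1_x).$$
This identifies $\cB$ with the category of free $A$-modules in $\cT$.

Up to an associator, we have $\widetilde{f}=(m\otimes1_y)(1_A\otimes f')$ for some $f':x\to A\otimes y$. This associator is unitary because $A$ is trivial. Hence
$$(\widetilde{f})^*=(1_A\otimes f'^*)(m^*\otimes1_y),$$
which is a module map by lemma \ref{lem:rigid}. We define $f^*$ by $\widetilde{f^*}=(\widetilde{f})^*$. This makes $\cB$ a $C^*$-category. It extends the structure on $\cT$, since $\widetilde{f}=1_A\otimes f$ for $f$ in $\cT$. In particular, the braiding is unitary.

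The module map attached to $f\otimes1_z$ is the conjugate of $\widetilde{f}\otimes1_z$ by the unitary $\alpha_{A,x,z}$. Thus $(f\otimes1_z)^*=f^*\otimes1_z$. Conjugating by the braiding gives $(1_z\otimes f)^*=1_z\otimes f^*$, and these two identities finish the proof.
\end{proof}

\begin{Theorem}\label{thm:inner}
Let $\cB$ be any braided fusion category. There are inner products on the spaces $V_{ab}^c$ such that, in orthonormal bases, $\cB_{-1}$ and $\cB^{\dagger}$ have the same matrices.
\end{Theorem}
\begin{proof}
Assume first that $\cB$ is non-degenerate. Using proposition \ref{prop:metricB}, we define an inner product on $V_{ab}^c$ by $\langle v,w\rangle\,1_c=w^*v$. Adjoints commute with $\otimes$. Hence orthonormal bases of these spaces induce orthonormal bases of $\Hom(d,(a\otimes b)\otimes c)$ and $\Hom(d,a\otimes(b\otimes c))$. In these bases, the equations $\alpha_{-1}=(\alpha^*)^{-1}$ and $\sigma=(\sigma^*)^{-1}$ are the desired statement.

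In general, $\cB$ is a fusion subcategory of its Drinfeld center, which is a non-degenerate braided fusion category. We restrict the inner products, and use the third part of proposition \ref{prop:circle}.
\end{proof}

\begin{Remark}
The ratio of two such systems of inner products is a gauge automorphism of $\cB_{-1}$ that is diagonalizable with positive eigenvalues. By lemma \ref{lem:coboundary}, the inner products are therefore unique up to a coboundary.
\end{Remark}

\begin{Corollary}
Suppose that each representation $\Hom(d,a\otimes b\otimes c)$ of the pure braid group on three strands preserves some inner product. Then $\cB$ admits a unitary structure.
\end{Corollary}
\begin{proof}
A flat metric is harmonic, with $\phi=0$. So $\cB_{-1}=\cB$, and theorem \ref{thm:inner} says that $F$ and $R$ are unitary.
\end{proof}

\section{Comparing a Braided Fusion Category with its Conjugate}\label{sec:comparing}

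\subsection{Pivotal Structures}

Let $\cB$ be any braided fusion category. We fix orthonormal bases as in theorem \ref{thm:inner}, so that $\cB_{-1}=\cB^{\dagger}$. By proposition \ref{prop:circle}, we then have $(\cB_t)^{\dagger}=\cB_{-t}$ for all $t$.

By (O2), there is a continuous family of gauge transformations
$$g_s:\cB\to\cB_{e^{is}},\qquad s\in\mathbb{R},\qquad g_0=1.$$
By lemma \ref{lem:coboundary}, any two such families differ by coboundaries. The two equivalences $\cB\to\cB^{\dagger}$ of the introduction are $g_{\pi}$ and $g_{-\pi}$.

\begin{Lemma}\label{lem:adjoint}
We have $g_s^*\sim g_{-s}$.
\end{Lemma}
\begin{proof}
The inverse of $g_s^{\dagger}$ is a gauge transformation $g_s^*:\cB_{-e^{is}}\to\cB_{-1}$. Acting by $-e^{-is}$, we see that it is also a gauge transformation $\cB\to\cB_{e^{-is}}$. It is continuous in $s$ and equal to $1$ at $s=0$, so the claim follows from uniqueness.
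\end{proof}

\begin{Theorem}\label{thm:pivotal}
We have $g_{\pi}\sim g_{-\pi}$ if and only if $\cB$ admits a pivotal structure.
\end{Theorem}
\begin{proof}
Write $\mathsf{D}\cB$ for $(\cB^{op})^m$, with the simple object $a^{\vee}$ labelled by $a$. A gauge transformation $g:\cB\to\cB'$ induces $\mathsf{D}g:\mathsf{D}\cB\to\mathsf{D}\cB'$, whose matrices are the inverse transposes of those of $g$. By proposition \ref{prop:circle}, we have
$$(\mathsf{D}\cB)_t=\mathsf{D}(\cB_{\overline{t}}),\qquad(\mathsf{D}\cB)^{\dagger}=\mathsf{D}(\cB^{\dagger}).$$
The left dual functor is a gauge transformation $L:\cB\to\mathsf{D}\cB$, well defined up to a coboundary. The same matrices then give gauge transformations
\begin{equation}\label{eqn:L}
L:\cB_t\to\mathsf{D}(\cB_{\overline{t}}).
\end{equation}
Let $L':\cB_{-1}\to\mathsf{D}(\cB_{-1})$ be the left dual functor of $\cB_{-1}$. We compare $L'$ with the case $t=-1$ of (\ref{eqn:L}) in two ways.

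Both $Lg_s$ and $\mathsf{D}(g_{-s})L$ are gauge transformations $\cB\to\mathsf{D}(\cB_{e^{-is}})$. They are continuous in $s$ and agree at $s=0$, so they differ by coboundaries. Further, monoidal equivalences commute with left duals, so that $\mathsf{D}(g_{-\pi})L\sim L'g_{-\pi}$. Together, these give
\begin{equation}\label{eqn:compare}
Lg_{\pi}\sim L'g_{-\pi}.
\end{equation}

Next, both $L$ and $L^{\dagger}=(L^*)^{-1}$ are gauge transformations $\cB_{-1}\to\mathsf{D}(\cB_{-1})$. Their ratio $L^*L$ is a gauge automorphism of $\cB_{-1}$ with positive definite matrices. By lemma \ref{lem:coboundary}, we get $L\sim L^{\dagger}$. In view of (\ref{eqn:compare}), we find that $g_{\pi}\sim g_{-\pi}$ if and only if $L^{\dagger}\sim L'$.

Reversing the arrows turns left duals into right duals. So $L^{\dagger}$ is the right dual functor of $\cB^{\dagger}=\cB_{-1}$, while $L'$ is its left dual functor. These two monoidal functors are isomorphic exactly when $\cB^{\dagger}$, or equivalently $\cB$, admits a pivotal structure.
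\end{proof}

\begin{Corollary}\label{cor:hermitianC}
Every pivotal braided fusion category is Hermitian over $\mathbb{C}$.
\end{Corollary}
\begin{proof}
By lemma \ref{lem:adjoint} and theorem \ref{thm:pivotal}, we have $g_{\pi}^*=\partial u\cdot g_{\pi}$ for some $u$. Taking adjoints shows that $|\partial u|=1$, so we may replace $u$ by $u/|u|$. Choose $w$ with $w_a^2=u_a$ for all $a$, and put $Q=\partial w\cdot g_{\pi}$. Then $Q$ is a gauge transformation $\cB\to\cB^{\dagger}$, and $Q^*=(\partial w)^{-1}\,\partial u\cdot g_{\pi}=Q$.
\end{proof}

\subsection{Main Theorem}

We will use the following special case of \cite[Th\'eor\`eme 1.3]{MB}.
\begin{enumerate}
\item[(MB)] Let $Y$ be a smooth geometrically irreducible variety over a totally real number field. If $Y$ has a point at every real place, then it has a point over a totally real finite extension.
\end{enumerate}

\begin{Theorem}\label{thm:main}
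Let $\cB$ be a braided fusion category over $\mathbb{C}$.
\begin{enumerate}
\item There is a gauge transformation $\cB\to\cB^{\dagger}$, and $\cB$ is defined over a CM number field.
\item If $\cB$ admits a pivotal structure, then $\cB$ is Hermitian over a CM number field.
\end{enumerate}
In particular, every ribbon fusion category, and so every modular category, is the complexification of a Hermitian ribbon category over a CM number field.
\end{Theorem}
\begin{proof}
The gauge transformation is $g_{\pi}$. Let $O$ be the $\Gamma$-orbit of $\xi$. It is a smooth irreducible locally closed subvariety of the space of tuples of invertible matrices. By (O1), it is defined over a number field. For $\gamma\in\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})$, the variety $\gamma O$ is the orbit of a Galois conjugate of $\cB$.

Let $\iota$ be the involution given by the inverse transpose, which is defined over $\mathbb{Q}$, and let $c$ be complex conjugation. Applying the first sentence to each Galois conjugate of $\cB$, we get $cO'=\iota O'$ for every conjugate $O'$ of $O$. Hence
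$$c\gamma O'=\iota\gamma O'=\gamma\iota O'=\gamma cO'.$$
The kernel of the Galois action on the finite set of conjugates of $O$ thus cuts out a Galois number field in whose Galois group $c$ is central. Adjoining $\sqrt{-1}$, we obtain a Galois CM field $K$ over which $O$ is defined. Let $K^+$ be its maximal real subfield.

The Weil restriction of $O$ from $K$ to $K^+$ is smooth and geometrically irreducible. At each real place, its points are the complex points of a conjugate of $O$. By (MB), $O$ has a point over the compositum of $K$ with a totally real number field. This compositum is a CM field, which proves the first part.

Now assume that $\cB$ is pivotal. On the $K$-variety $O\times\Gamma$, consider the semilinear map
$$\tau(\eta,Q)=\big((Q\cdot\eta)^{\dagger},\,Q^*\big).$$
It is well defined because $O^{\dagger}=O$. It is an involution because $(Q\cdot\eta)^{\dagger}=(Q^*)^{-1}\cdot\eta^{\dagger}$. As $O\times\Gamma$ is quasi-projective, $\tau$ defines a form $Y$ of it over $K^+$, which is smooth and geometrically irreducible.

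At a real place of $K^+$, the points of $Y$ are the pairs $(\eta,Q)$ such that $\eta$ lies in the corresponding conjugate of $O$, $Q^*=Q$, and $Q\cdot\eta=\eta^{\dagger}$. Every Galois conjugate of $\cB$ is pivotal, so such pairs exist by corollary \ref{cor:hermitianC}. By (MB), $Y$ has a point over a totally real extension $K'$ of $K^+$. This says precisely that $\cB$ is Hermitian over the CM field $KK'$.

For the last assertion, we adjoin the eigenvalues of the twist, which keeps the field CM, and apply lemma \ref{lem:turaev}.
\end{proof}

\begin{Example}
Let $\cB$ have two simple objects $\one$ and $x$, with $x\otimes x\cong\one\oplus x$. In a suitable gauge, the only non-trivial associator matrix is
$$F=\begin{pmatrix}1/d&1\\1/d&-1/d\end{pmatrix},\qquad d^2=d+1.$$
We can take $Q_{xx}^{\one}=1/d$, and all the other components of $Q$ equal to $1$. Then $F$ preserves the induced form $\mathrm{diag}(1/d,1)$. This form is definite for the Fibonacci category, and indefinite for the Yang--Lee category. The braiding takes values in the CM field $\mathbb{Q}(e^{2\pi i/5})$.
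\end{Example}

We end with some consequences that need no pivotal structure. We write $\cB^{rev}$ for $\cB$ with the reverse braiding.

\begin{Corollary}\label{cor:witt}
For every braided fusion category $\cB$, there is a braided equivalence $\overline{\cB}\simeq\cB^{rev}$. In particular, complex conjugation acts by inversion on the Witt group of \cite{DMNO}, and the class of a non-degenerate braided fusion category defined over $\mathbb{R}$ has order at most two.
\end{Corollary}
\begin{proof}
Theorem \ref{thm:main} gives $\overline{\cB}\simeq\cB^{op}$. Duality gives $\cB^{op}\simeq\cB^m$, and the braiding gives $\cB^m\simeq\cB^{rev}$. The inverse of the Witt class of $\cB$ is the class of $\cB^{rev}$.
\end{proof}

\begin{Corollary}
The complex conjugate of a fusion category, or of a fusion 2-category, is Morita equivalent to its monoidal opposite.
\end{Corollary}
\begin{proof}
Let $\mathcal{C}$ be a fusion category. By corollary \ref{cor:witt}, we have
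$$\mathcal{Z}(\overline{\mathcal{C}})\simeq\mathcal{Z}(\mathcal{C})^{rev}\simeq\mathcal{Z}(\mathcal{C}^{\otimes op}).$$
Fusion categories with braided equivalent centers are Morita equivalent \cite[Theorem 3.1]{ENO2}.

By \cite[Theorem 4.2.2]{D2}, every fusion 2-category is Morita equivalent to $\mathbf{Mod}(\cB)$ for some braided fusion category $\cB$. The conjugate of $\mathbf{Mod}(\cB)$ is $\mathbf{Mod}(\overline{\cB})$, and its monoidal opposite is $\mathbf{Mod}(\cB^{rev})$. These are equivalent by corollary \ref{cor:witt}.
\end{proof}

\begin{Remark}
By lemma \ref{lem:adjoint} and theorem \ref{thm:pivotal}, the canonical forms $g_{\pi}$ can be made Hermitian by a coboundary only if $\cB$ is pivotal. Removing the pivotal hypothesis from our construction is therefore equivalent to proving that every braided fusion category is pivotal.
\end{Remark}

\end{document}
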